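\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Ag}{\mathfrak{A}_g}
\newcommand{\Hg}{\mathfrak{H}_g}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\biZar}{\mathrm{biZar}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\bar}{\overline}

\begin{document}
\title[Ergodic Ax--Schanuel for the Betti map]{An ergodic Ax--Schanuel theorem for the Betti map and an application to torsion loci}
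\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G10, 14G35, 32Q15, 37C85}

\begin{abstract}
We prove that the Betti foliation on any irreducible subvariety of a complex abelian scheme is ergodic unless it has a non-constant rational first integral. Hence almost every leaf is dense in its Zariski closure. As an application, almost all Galois conjugates in a generic sequence of positive dimensional torsion leaves equidistribute individually.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We determine the closure, in the usual topology, of almost every fiber of the Betti map on an arbitrary subvariety of an abelian scheme. We then apply the result to the distribution of torsion loci.

Let $\cA\to S$ be an abelian scheme of relative dimension $g$ over a complex variety, and let $X\subseteq\cA$ be an irreducible subvariety of dimension $n$. Writing an abelian logarithm as a real combination of $2g$ periods gives a multivalued real analytic map $b$ from $X$ to $\R^{2g}$, the \textit{Betti map}. Let $2r$ be the maximal rank of $b$ on the smooth locus of $X$, and let $X^\circ$ be the set of smooth points where it is attained. The local fibers of $b$ foliate $X^\circ$ by complex manifolds of dimension $k=n-r$. This is the \textit{Betti foliation}. In general it is not holomorphic, and its holonomy preserves no metric.

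A \textit{rational first integral} is a rational function on $X$ which is constant along the leaves. A measurable function on $X^\circ$ is \textit{invariant} if locally it agrees almost everywhere with a function of $b$. The foliation is \textit{ergodic} if every bounded invariant function is almost everywhere constant. In that case each measurable union of leaves is null or conull. All null sets refer to the Lebesgue measure class.

\begin{thm}[ergodic Ax--Schanuel for the Betti map]\label{Main}
The following conditions on $X$ are equivalent.
\begin{enumerate}
\item[(i)] $X$ is the Zariski closure of an irreducible complex analytic germ on which $b$ is constant.
\item[(ii)] Every rational first integral is constant.
\item[(iii)] For almost every $x\in X^\circ$, the leaf through $x$ is dense in $X(\C)$.
\item[(iv)] The Betti foliation of $X$ is ergodic.
\end{enumerate}
\end{thm}

Nothing is assumed about the monodromy or the dimension of $X$. So the ergodic decomposition of a Betti foliation is always algebraic.

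\begin{cor}\label{CorDecomp}
For every $X$ there is a dominant rational map $q\colon X\dashrightarrow B$, with irreducible general fibers, such that almost every fiber satisfies the conditions of Theorem~\ref{Main}. For almost every $x$, the leaf through $x$ is dense in the fiber of $q$ through $x$. In particular its closure for the usual topology equals its Zariski closure.
\end{cor}

In the generic case a dimension count decides. Denote by $\Ag$ the universal abelian variety.

\begin{cor}\label{CorGeneric}
If the image of $X$ in $\Ag$ has dimension $>g$ and lies in no proper special subvariety, then the Betti foliation of $X$ is ergodic.
\end{cor}

The rank of the Betti map was studied by Andr\'e--Corvaja--Zannier \cite{ACZ}. Gao's mixed Ax--Schanuel theorem \cite{GaoAS} controls the \textit{Zariski} closures of the leaves. It led to a formula for $r$ \cite{GaoRank}, later extended to normal functions \cite{GZ}, and it is an input to the uniform Mordell--Lang and relative Manin--Mumford theorems \cite{DGH,GH}. Theorem~\ref{Main} uses Gao's theorem, and replaces Zariski density by density and ergodicity. The analogous statement for linear foliations of an abelian variety is false, because a Zariski dense leaf can lie in a real subtorus.

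Topological closures have been studied for the Ax--Lindemann problem \cite{UY,PSflows,LM}. Cantat--Gao--Habegger--Xie \cite{CGHX} used the dynamics of the Betti foliation on the total space $\cA$, where it amounts to the action of the monodromy group on a torus. The earlier results closest to ours concern isoperiodic foliations on whole moduli spaces or strata of differentials \cite{CDF,Win,CD,ACD}. For forms with two simple poles $P,Q$ and real periods, treated in \cite{CD}, the isoperiodic foliation is the Betti foliation of the point $P-Q$ of the Jacobian. Those works obtain finer information on individual leaves, but they rely on degenerations and surgeries which are unavailable on a general subvariety.

We do not classify the exceptional leaves, and we do not know whether \textit{every} Zariski dense leaf is dense. Our results also say nothing when $k=0$, so they do not touch the relative Bogomolov conjecture.

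\subsection*{Application to torsion loci}
For non-degenerate $X$, that is for $k=0$, K\"uhne \cite{Kuh} and Yuan--Zhang \cite{YZ} proved that Galois orbits of generic small points equidistribute. When $k>0$, torsion points move in families. A single family may then equidistribute by itself.

Assume that $\cA/S$ and $X$ are defined over a number field $K\subseteq\C$, and that $X$ is locally closed in a projective space over $K$ with Fubini--Study form $\theta_{\mathrm{FS}}$. A \textit{torsion leaf} is an irreducible closed subvariety of $X$ of dimension $k$ which consists of torsion points and meets $X^\circ$. Torsion leaves are defined over $\bar\Q$, and they are dense if $r=g$. A sequence of subvarieties is \textit{generic} if each proper closed subvariety of $X$ contains only finitely many of its terms. For $Z\subseteq X$ of dimension $k$, let $\mu_Z$ be the probability measure proportional to $[Z]\wedge\theta_{\mathrm{FS}}^k$. Let $\mu_X$ be the probability measure proportional to $\omega^r\wedge\theta_{\mathrm{FS}}^k$, where $\omega$ is the Betti form of \S\ref{SubBetti}.

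\begin{thm}\label{ThmTorsion}
Assume that $k\ge1$ and that $X$ satisfies the conditions of Theorem~\ref{Main}. Let $(Z_j)$ be a generic sequence of torsion leaves. For every $\varphi\in C_c(X(\C))$ and $\delta>0$, the proportion of $\mathrm{Gal}(\bar\Q/K)$-conjugates $Z$ of $Z_j$ with
\[
\Big|\int\varphi\,d\mu_Z-\int\varphi\,d\mu_X\Big|>\delta
\]
tends to $0$ as $j\to\infty$.
\end{thm}

No lower bound on $\deg Z_j$ is required. For an example, take the point $\infty_+-\infty_-$ on the Jacobians of the curves $y^2=P(x)$ with $\deg P=2g+2$. Corollary~\ref{CorGeneric} applies to every Hodge generic subfamily with more than $g$ moduli. The torsion leaves are families of polynomials $P$ whose Pell--Abel equation is solvable.

\subsection*{Outline of the paper}
In \S\ref{SecBetti} we recall the Betti form and the Ax--Schanuel theorem. In \S\ref{SecZariski} we compute the Zariski closures of the leaves. The ergodicity is proven in \S\ref{SecSmoothing}--\S\ref{SecEnd}, and Theorem~\ref{ThmTorsion} in \S\ref{SecTorsion}.

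The main step is \S\ref{SecSmoothing}, which concerns the null foliation of any closed semipositive form $\omega$. We smooth an invariant function using the Laplacians of the K\"ahler metrics $\omega+\ep\alpha$, which collapse the leaves as $\ep\to0$. The identity $\|dd^cv\|=\|\Delta v\|$ has no curvature term, so it is uniform in $\ep$. It shows that the smoothing does not lose the function in the limit. It also shows that for the smoothed function $f$, the form $d^cf$ is invariant. In \S\ref{SecRigid}, the Ax--Schanuel theorem then confines $df$ to the unitary part of the variation of Hodge structure. That part is excluded in \S\ref{SecEnd}, by means of a Galois conjugate factor of the monodromy group.

Collapsing limits of Laplacians are a classical tool for Riemannian foliations; see \cite{AK}. The obstruction to the invariance of $d^cf$ is the twist of Bedford--Burns \cite{BB}. For a related result on smooth potentials when $r=1$, see Koike \cite{Koi}.

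\section{The Betti foliation}\label{SecBetti}

\subsection{Betti map and Betti form}\label{SubBetti}
We take $\Ag$ with a polarization of type $D$ and level at least $3$. As in \cite[\S2]{GaoAS}, its uniformization is $\bu\colon\R^{2g}\times\Hg\to\Ag$, with holomorphic coordinates
\[
(a_1,a_2,s)\mapsto(z,s)=(Da_1+sa_2,s)\in\C^g\times\Hg .
\]
Thus $s\in\Hg$ defines a complex structure $J_s$ on $\R^{2g}$. The group $\R^{2g}\rtimes\Sp_{2g}(\R)$ acts holomorphically, and by affine maps on the first factor. So $J_{\gamma s}=\gamma J_s\gamma^{-1}$ for $\gamma\in\Sp_{2g}(\R)$. Let $\Psi$ be the symplectic form, with the sign for which $\Psi(v,J_sv)>0$.

Let $X$ be a smooth irreducible quasi-projective variety with a morphism $\iota\colon X\to\Ag$. On the universal cover, $\iota$ lifts to
\[
(b,\tau)\colon\tilde X\to\R^{2g}\times\Hg .
\]
Since $D\,da_1+s\,da_2=dz-ds\cdot a_2$, the differential $db\colon T_x\tilde X\to(\R^{2g},J_{\tau(x)})$ is complex linear. So the \textit{Betti form} $\omega=b^*\Psi$ is a closed semipositive real analytic $(1,1)$-form on $X$, with kernel $\ker db$. We have $\omega^{r+1}=0$ and $X^\circ=\{\omega^r\ne0\}$. A \textit{plaque} is a connected piece of a leaf in a foliation chart.

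\subsection{Bi-algebraic subvarieties}
We use the following known facts. The superscript $\biZar$ denotes the bi-algebraic closure.

\begin{enumerate}
\item[(B1)] The irreducible bi-algebraic subvarieties $F\subseteq\Ag$ are the weakly special ones. Each component of $\bu^{-1}(F)$ is a complex manifold $(v+V_{F,\R})\times\cD_F$. Here $V_F\subseteq\Q^{2g}$ is a subspace of dimension $2g_F$ and $\cD_F\subseteq\Hg$ is algebraic \cite[\S3.3, \S3.4]{GaoAS}.
\item[(B2)] There are countably many pairs of Shimura morphisms $i\colon M\to\Ag$ and $\psi\colon M\to M'$, with $i$ finite, such that the weakly special subvarieties are the images $F=i(F')$ of the connected components $F'$ of the fibers of $\psi$ \cite[Definition~4.1]{Pink}. The number $g_F$ depends only on $(i,\psi)$.
\item[(B3)] Let $\Gamma\subseteq\Q^{2g}\rtimes\Sp_{2g}(\Z)$ be the monodromy group of $\iota$, and let $N$ be the identity component of its Zariski closure. Then $N$ is an extension of a semisimple $\Q$-group $G\subseteq\Sp_{2g}$ by $V=N\cap\Q^{2g}$. The $N(\R)^+$-orbit containing the image of $\tilde X$ uniformizes $\iota(X)^{\biZar}$. For $s$ in the projection of this orbit to $\Hg$, the operator $J_s$ preserves $V_\R$ and induces a Cartan involution of $G_\R$. See \cite[\S5]{And} and \cite[Theorem~8.1]{GaoAO}.
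\item[(B4)] (Ax--Schanuel, \cite[Theorem~3.5]{GaoAS}.) For an irreducible complex analytic germ $\tilde Z$ in $\R^{2g}\times\Hg$,
\[
\dim\tilde Z^{\Zar}+\dim\bu(\tilde Z)^{\Zar}\ge\dim\tilde Z+\dim\bu(\tilde Z)^{\biZar}.
\]
\end{enumerate}

\subsection{First reductions}\label{SubRed}
In Theorem~\ref{Main}, (iv) implies (iii). Indeed the union of the leaves meeting a non-empty open set is open, hence conull, and the topology has a countable basis. Also (iii) implies (i), because a leaf has the same Zariski closure as each of its germs. It remains to prove (i)$\Rightarrow$(ii)$\Rightarrow$(iv).

The rational first integrals are the $\varphi\in\C(X)$ with $d\varphi\wedge\omega^r=0$. They form a field $\C(B)$ which is algebraically closed in $\C(X)$. This defines $q\colon X\dashrightarrow B$. On a finite cover of $X$, the first integrals are exactly the functions algebraic over $\C(B)$, as one sees from minimal polynomials.

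We may replace $X$ by a dense Zariski open subset, or by a connected finite \'etale cover. This puts us in the situation of \S\ref{SubBetti}. If $\iota$ factors through a smooth surjection $X\to X'$ with connected fibers, we may also replace $X$ by $X'$. Each of these operations preserves (i) and turns (ii) into an equivalent condition. Moreover ergodicity for the new variety implies it for the old one.

So until the end of \S\ref{SecEnd} we assume that \textit{$\iota$ is an immersion, and $q$ is a smooth surjective morphism with irreducible fibers}.

\section{Zariski closures of the leaves}\label{SecZariski}

The computation in the next lemma follows \cite[\S9]{GaoAS}; compare \cite{GaoRank}. By (B1), the Betti fibers have codimension $g_F$ in each component of $\bu^{-1}(F)$. This gives:
\begin{enumerate}
\item[$(*)$] If $Y'\subseteq X$ is an irreducible analytic germ with $\iota(Y')\subseteq F$, then $b$ is constant on a subgerm of $Y'$ of codimension at most $g_F$.
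\end{enumerate}

\begin{lemma}\label{LemAS}
Let $x\in X$, and let $Z$ be a component of maximal dimension $l$ of the germ at $x$ of the Betti fiber. Put $Y=Z^{\Zar}$ and $F=\iota(Y)^{\biZar}$. Then $Y$ is an irreducible component of $\iota^{-1}(F)$ of dimension $l+g_F$, and $\tau(Z)$ is Zariski dense in $\cD_F$.
\end{lemma}
\begin{proof}
By $(*)$, each irreducible component of $\iota^{-1}(F)$ through $x$ has dimension at most $l+g_F$. The lift $\{b(x)\}\times\tau(Z)$ of $\iota(Z)$ lies in the algebraic set $\{b(x)\}\times\tau(Z)^{\Zar}$. So (B4) gives
\[
\dim\tau(Z)^{\Zar}+\dim Y\ge l+g_F+\dim\cD_F .
\]
As $\tau(Z)^{\Zar}\subseteq\cD_F$, all these inequalities are equalities.
\end{proof}

\begin{prop}\label{PropZar}
There is a countable union $\Xi$ of proper closed subvarieties of $X$ with the following properties. At each $x\notin\Xi$ the Betti fiber has dimension at most $k$. For $x\in X^\circ\setminus\Xi$, the leaf through $x$ is Zariski dense in $q^{-1}(q(x))$.
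\end{prop}
\begin{proof}
For each pair $(i,\psi)$ in (B2), let $W=(X\times_{\Ag}M)_{\mathrm{red}}$, which is finite over $X$. Choose a dense Zariski open $X_W\subseteq X$ over which $W$ is \'etale (possibly empty) and $\psi|_W$ has locally constant rank. Let $\Xi$ be the union of the sets $X\setminus X_W$.

Let $x\notin\Xi$ and take $Z,l,Y,F$ as in Lemma~\ref{LemAS}. Write $F=i(F')$ as in (B2). Then $Y\cap X_W$ is covered by an irreducible subvariety $Y'$ of a connected component $W'$ of $W|_{X_W}$, such that $Y'$ maps into $F'$. Consider the connected component containing $Y'$ of the fiber of $\psi|_{W'}$. It projects into $\iota^{-1}(F)$, so it has dimension $l+g_F$ by Lemma~\ref{LemAS}. Hence all fibers of $\psi|_{W'}$ are smooth of this dimension.

By $(*)$, every point of $W'$ lies on an analytic germ of dimension at least $l$ on which both $b$ and $\psi$ are constant. Looking at a point over $X^\circ$, we get $l\le k$.

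If $x\in X^\circ$, then $l=k$, so $\psi$ is constant on the leaves of $W'$. The rational functions on $\psi(W')$ are then first integrals, hence algebraic over $\C(B)$. Thus the fibers of $q$ have dimension at most $l+g_F=\dim Y$. Since $Y\subseteq q^{-1}(q(x))$, these two varieties are equal.
\end{proof}

\begin{cor}\label{CorConn}
The preimage $\tilde X^\circ$ of $X^\circ$ in $\tilde X$ is connected.
\end{cor}
\begin{proof}
It suffices to show that the real analytic set $X\setminus X^\circ$ has codimension at least $2$. Otherwise it contains a piece of real hypersurface on which $b$ has constant rank at most $2r-2$. The fibers of $b$ on this hypersurface have real dimension at least $2k+1$. By Proposition~\ref{PropZar} the hypersurface lies in $\Xi$, which is impossible.
\end{proof}

\begin{cor}\label{CorOneTwo}
In Theorem~\ref{Main}, \textup{(i)} implies \textup{(ii)}.
\end{cor}
\begin{proof}
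Let $\varphi$ be a non-constant first integral. By (i), some local irreducible component $Z$ of a Betti fiber is Zariski dense. Pick $x\in Z\setminus\Xi$ which lies on no other component and at which $\varphi$ is regular. Then $\dim Z\le k$ and $\varphi|_Z$ is non-constant. So the fiber of $(b,\varphi)$ has dimension $<k$ at $x$.

Near $x$, the fibers of $(b,\varphi)$ are fibers of the holomorphic map $(a,\varphi)$ on
\[
\{(x',a)\in\tilde X\times\C^{2g}:z(x')=Da_1+\tau(x')a_2\}.
\]
By upper semicontinuity they have dimension $<k$ at all points near $x$. This is false on the dense set $X^\circ$.
\end{proof}

\section{Smoothing invariant functions}\label{SecSmoothing}

This section is purely analytic. Let $(X,\alpha)$ be a complete K\"ahler manifold of dimension $n$ and finite volume. Let $\omega$ be a smooth closed $(1,1)$-form with $0\le\omega\le\alpha$. Assume, for some $0<r<n$, that $\omega^{r+1}=0$ and that $X^\circ=\{\omega^r\ne0\}$ is conull. On $X^\circ$ the kernel of $\omega$ is a foliation by complex manifolds of dimension $k=n-r$. Put
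\[
m=\omega^r\wedge\alpha^k,\qquad T=\omega^r\wedge\alpha^{k-1}.
\]
A form on $X^\circ$ with $L^2_{\mathrm{loc}}$ coefficients is \textit{basic} if it is locally pulled back from the space of plaques. Equivalently, the form and its exterior derivative are killed by contraction with vector fields tangent to the leaves. Let $\cI\subseteq L^2(m)$ be the closed subspace of real basic functions. Define a differential operator $\Delta_\perp$ on $X^\circ$ by
\[
(\Delta_\perp f)\,m=r\,dd^cf\wedge\omega^{r-1}\wedge\alpha^k .
\]
It is symmetric for $m$ by Stokes' formula. Norms and inner products without an index are those of $L^2(m)$.

\begin{thm}\label{ThmSmooth}
The functions $f\in\cI$ with the following two properties are dense in $\cI$.
\begin{enumerate}
\item[(a)] The form $df$ is in $L^2_{\mathrm{loc}}(X^\circ)$, and $d^cf$ is basic.
\item[(b)] There is $C$ such that $\|\Delta_\perp^jf\|\le C^{j+1}$ for all $j\ge0$.
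\end{enumerate}
\end{thm}

\subsection{Cut-off functions}

\begin{lemma}\label{LemCut}
There are $\chi_j\in C_c^\infty(X^\circ)$ with $0\le\chi_j\le1$, equal to $1$ on any given compact subset of $X^\circ$ for $j\gg0$, such that $\int|d\chi_j|_\alpha^2\,dm\to0$.
\end{lemma}
\begin{proof}
By completeness, there is $\eta\in C_c^\infty(X)$ with values in $[0,1]$, equal to $1$ on a given compact set, and with $\sup|d\eta|_\alpha$ as small as we like. The function $w=m/\alpha^n$ is smooth and non-negative. So Taylor's formula gives $|dw|^2\le Cw$ on the support of $\eta$.

Let $\lambda\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. On the support of $\eta$, the function $|d(\lambda(w/\delta))|^2\,w$ is bounded independently of $\delta$. It vanishes outside $\{\delta\le w\le2\delta\}$, whose volume tends to $0$ with $\delta$. Take $\chi=\eta\cdot\lambda(w/\delta)$ with $\delta$ small.
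\end{proof}

\subsection{Collapsing the leaves}
For $0<\ep\le1$, the form $\omega_\ep=\omega+\ep\alpha$ is a complete K\"ahler metric. Normalize its volume form as
\[
m_\ep=\tbinom nr^{-1}\ep^{-k}\omega_\ep^n,\qquad\text{so that}\qquad m\le m_\ep\le m+C\ep\,\alpha^n .
\]
Write $\|\cdot\|_\ep$ and $\langle\cdot,\cdot\rangle_\ep$ for the norm and inner product of $L^2(m_\ep)$. Suppose that $\|v_\ep\|_\ep$ is bounded and $v_\ep\to v$ weakly in $L^2(m)$. The Cauchy--Schwarz inequality for $m_\ep-m$ gives
\begin{equation}\label{EqWeak}
\langle f,v_\ep\rangle_\ep\to\langle f,v\rangle\quad\text{for every bounded }f.
\end{equation}

For a real $(1,1)$-form $\beta$, let $|\beta|_\ep^2$ be the sum of the squares of its eigenvalues relative to $\omega_\ep$. Let $\Delta_\ep v$ be the trace of $dd^cv$ relative to $\omega_\ep$. This is a positive multiple of the Laplace--Beltrami operator. By completeness it is essentially self-adjoint on $C_c^\infty(X)\subseteq L^2(m_\ep)$ \cite{Str}. We keep the name $\Delta_\ep$ for its closure, which is non-positive. Expanding $\omega_\ep^{n-1}$ gives
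\begin{equation}\label{EqExpand}
(\Delta_\ep v)\,m_\ep=\frac k\ep\,dd^cv\wedge T+dd^cv\wedge\Theta_\ep,\qquad
\Theta_\ep=r\,\omega^{r-1}\wedge\alpha^k+O(\ep).
\end{equation}
The form $\Theta_\ep$ is positive and $\omega_\ep\wedge\Theta_\ep\le n\,m_\ep$. Hence
\begin{equation}\label{EqTheta}
|\beta\wedge\Theta_\ep|\le n\,|\beta|_\ep\,m_\ep .
\end{equation}

\begin{lemma}\label{LemIdent}
Let $v$ be in the domain of $\Delta_\ep$, and let $f\in\cI$ be bounded. Then
\[
\int|dd^cv|_\ep^2\,dm_\ep=\|\Delta_\ep v\|_\ep^2\qquad\text{and}\qquad\int f\,dd^cv\wedge T=0 .
\]
\end{lemma}
\begin{proof}
First let $v\in C_c^\infty(X)$. We have
\[
n(n-1)\,(dd^cv)^2\wedge\omega_\ep^{n-2}=\big((\Delta_\ep v)^2-|dd^cv|_\ep^2\big)\,\omega_\ep^n ,
\]
and the left side has integral $0$. This is the first identity. Next, the current $fT$ is closed on $X^\circ$, and the positive form $T$ is dominated by its trace $m$. So
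\[
\Big|\int\chi_jf\,dd^cv\wedge T\Big|=\Big|\int f\,d\chi_j\wedge d^cv\wedge T\Big|\le C\int|d\chi_j|_\alpha\,dm\to0
\]
by Lemma~\ref{LemCut}. This is the second identity.

In general, approximate $v$ in the graph norm by $v_i\in C_c^\infty(X)$. By the first identity $dd^cv_i\to dd^cv$ in $L^2$. Since $\ep$ is fixed and the volume is finite, both identities pass to the limit.
\end{proof}

\begin{lemma}\label{LemLimit}
Let $\ep\to0$ along a sequence. Let $v_\ep$ be in the domain of $\Delta_\ep$, with $\|v_\ep\|_\ep+\|\Delta_\ep v_\ep\|_\ep$ bounded. Assume that $v_\ep\to v$ and $\Delta_\ep v_\ep\to v'$ weakly in $L^2(m)$. Then $v$ belongs to $\cI$ and satisfies \textup{(a)}. Moreover $\Delta_\perp v$ is the orthogonal projection of $v'$ to $\cI$.
\end{lemma}
\begin{proof}
Integration by parts and Lemma~\ref{LemIdent} give
\begin{equation}\label{EqBound}
\int\big(|dv_\ep|_\ep^2+|dd^cv_\ep|_\ep^2\big)\,dm_\ep\le C .
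\end{equation}
As $\omega_\ep\le2\alpha$ and $m_\ep\ge m$, the forms $dv_\ep$ and $dd^cv_\ep$ are bounded in $L^2_{\mathrm{loc}}(X^\circ)$. So they converge weakly there to $dv$ and $dd^cv$.

A vector field $\xi$ tangent to the leaves has length $|\xi|_\ep=\sqrt\ep\,|\xi|_\alpha$. By \eqref{EqBound}, its contractions with $dv_\ep$, $d^cv_\ep$ and $dd^cv_\ep$ tend to $0$ in $L^2_{\mathrm{loc}}$. Therefore $v$ and $d^cv$ are basic. The $2r$-form $dd^cv\wedge\omega^{r-1}$ is then basic, so it is a basic function times $\omega^r$. Thus $\Delta_\perp v$ is basic.

On compact subsets of $X^\circ$, the functions $dd^cv_\ep\wedge\Theta_\ep/m_\ep$ converge weakly to $\Delta_\perp v$. They are bounded in $L^2(m_\ep)$ by \eqref{EqTheta} and \eqref{EqBound}. So $\Delta_\perp v\in\cI$, and the convergence is weak in $L^2(m)$.

Now let $f\in\cI$ be bounded. Multiply \eqref{EqExpand} by $f$ and integrate. The term in $1/\ep$ vanishes by Lemma~\ref{LemIdent}. Applying \eqref{EqWeak} to the other two terms gives $\langle f,v'\rangle=\langle f,\Delta_\perp v\rangle$. This proves the last claim, as bounded functions are dense in $\cI$.
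\end{proof}

\subsection{Proof of Theorem~\ref{ThmSmooth}}
Let $h\in\cI$ be bounded with $\|h\|\le1$, and let $\delta>0$. Choose $\varphi\in C_c^\infty(X^\circ)$ with $\|h-\varphi\|\le\delta$. Then choose $t>0$ with $t\|\Delta_\perp\varphi\|\le\delta$. We pass to subsequences of $\ep\to0$ without comment.

Put $u_\ep=(1-t\Delta_\ep)^{-1}h$. Then $\|u_\ep\|_\ep\le\|h\|_\ep$ and $t\Delta_\ep u_\ep=u_\ep-h$. Let $u$ be a weak limit, so that $\|u\|\le1$. Lemma~\ref{LemLimit} gives $u\in\cI$ and $t\Delta_\perp u=u-h$. Hence
\[
\lim\,\langle h-u_\ep,h\rangle_\ep=\langle h-u,h\rangle=\langle h-u,h-\varphi\rangle-t\langle u,\Delta_\perp\varphi\rangle\le3\delta .
\]
Let $h_\ep$ be the spectral projection of $h$ for $-\Delta_\ep$ and the interval $[0,1/t]$. Since $t\lambda/(1+t\lambda)\ge1/2$ for $\lambda>1/t$, the spectral theorem gives
\[
\|h-h_\ep\|_\ep^2\le2\langle h-u_\ep,h\rangle_\ep,\qquad\|\Delta_\ep^jh_\ep\|_\ep\le t^{-j}\|h\|_\ep .
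\]
By a diagonal argument, $\Delta_\ep^jh_\ep$ converges weakly to some $f_j$ for each $j\ge0$. We have $\|f_j\|\le t^{-j}$ and $\|h-f_0\|^2\le6\delta$. By Lemma~\ref{LemLimit}, each $f_j$ lies in $\cI$ and satisfies (a), and $\Delta_\perp f_j=f_{j+1}$. So $f_0$ satisfies (a) and (b). \qed

\section{Reduction to the unitary part}\label{SecRigid}

We return to the Betti form, and first check that \S\ref{SecSmoothing} applies.

\begin{lemma}\label{LemMetric}
The variety $X$ carries a complete K\"ahler form $\alpha\ge\omega$ of finite volume.
\end{lemma}
\begin{proof}
Let $\bar X$ be a smooth projective compactification with normal crossing boundary, and let $\theta$ be a Fubini--Study form on it. We claim that $\int_X\omega\wedge\theta^{n-1}<\infty$.

By \cite{PSdef}, the map $\bu$ is surjective and definable in $\R_{\mathrm{an},\exp}$ on a set whose projection to $\R^{2g}$ is bounded. So $b$ has a bounded definable determination on $X(\C)$, of class $C^1$ off a null set. Cover $X$ by the finitely many regions where a system of standard affine coordinates is bounded by $1$. On each region, $\omega\wedge\theta^{n-1}$ is a combination, with bounded coefficients, of pullbacks of the volume form by bounded definable maps to $\R^{2n}$. The fibers of such a map have a bounded number of isolated points. The claim follows from the area formula.

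By the Skoda--El Mir theorem, $\omega$ extends to a closed positive current on $\bar X$. So does a complete K\"ahler form $\omega_P$ of Poincar\'e type. Put $\alpha=\omega+\omega_P$. Then $\int_X\alpha^n$ is the mass of a non-pluripolar product on the compact K\"ahler manifold $\bar X$. It is finite by \cite[Proposition~1.6]{BEGZ}.
\end{proof}

\textit{From now until the end of the proof of Theorem~\ref{Main}, assume \textup{(ii)}.} If $r=0$ then $X$ is one leaf, and if $k=0$ then $X$ is a point. So we assume $0<r<n$.

Use the notation of (B3). After a finite \'etale cover we have $\Gamma\subseteq N(\R)^+$. Write the orbit in (B3) as $A\times\cD$, where $A=v+V_\R$. By Proposition~\ref{PropZar}, each leaf not contained in $\Xi$ is Zariski dense in $X$. Lemma~\ref{LemAS} then gives $\dim V=2r$, so $b\colon\tilde X^\circ\to A$ is a submersion. It also gives
\begin{equation}\label{EqDense}
\tau(P)\text{ is Zariski dense in }\cD\text{ for almost every plaque }P.
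\end{equation}

Let $\fg=\mathrm{Lie}\,G$, and let $\fg_{\mathrm{nc}}$ be the sum of the non-compact simple ideals of $\fg_\R$. Decompose
\[
V_\R=V_{\mathrm u}\oplus V_{\mathrm{nc}},\qquad V_{\mathrm u}=V_\R^{\fg_{\mathrm{nc}}},\qquad V_{\mathrm{nc}}=\fg_{\mathrm{nc}}V_\R .
\]
The summands are $\Psi$-orthogonal, and stable under $G$ and under $J_s$ for $s\in\cD$. The group generated by $\exp\fg_{\mathrm{nc}}$ is transitive on $\cD$, so $J_s|_{V_{\mathrm u}}$ does not depend on $s$. Thus $A_{\mathrm u}=A/V_{\mathrm{nc}}$ is a Hermitian affine space, and the induced map $b_{\mathrm u}\colon\tilde X\to A_{\mathrm u}$ is holomorphic.

\begin{prop}\label{PropUnitary}
Let $f\in\cI$ satisfy \textup{(a)} and \textup{(b)} of Theorem~\ref{ThmSmooth}. Then, locally on $X^\circ$, $f$ is a real analytic function of $b_{\mathrm u}$.
\end{prop}
\begin{proof}
In a foliation chart write $f=\Phi\circ b$, with $\Phi$ defined on an open subset of $A$. As $db$ is complex linear, $d^cf$ is a constant multiple of $d\Phi\circ J_\tau\circ db$. This form is basic. So for almost every $a$, the covector $\ell=d\Phi(a)$ has the following property: $\ell\circ J_s$ is a fixed covector $\ell'$ for all $s\in\tau(P_a)$, where $P_a$ is the plaque over $a$.

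For $s\in\cD$, the equation $\ell\circ J_s=\ell'$ says that $\ell-\sqrt{-1}\,\ell'$ vanishes on the $r$-dimensional space $\{a\in V_\C:Da_1+sa_2=0\}$. This is an algebraic condition on $s$. By \eqref{EqDense}, it holds on all of $\cD$ for almost every plaque.

Fix $s\in\cD$, and let $\xi\in\fg_\R$ anticommute with $J_s$. Differentiating $\ell\circ e^{t\xi}J_se^{-t\xi}=\ell'$ gives $\ell\circ\xi=0$. Such $\xi$ generate $\fg_{\mathrm{nc}}$, so $\ell$ vanishes on $V_{\mathrm{nc}}$. Hence locally $f=\Phi_{\mathrm u}\circ b_{\mathrm u}$.

As $b_{\mathrm u}$ is holomorphic and the decomposition is orthogonal, we have $\Delta_\perp^jf=(\Delta^j\Phi_{\mathrm u})\circ b_{\mathrm u}$, where $\Delta$ is a flat Laplacian on $A_{\mathrm u}$. By (b), the series
\[
\sum_{j\ge0}\frac{(-1)^jy^{2j}}{(2j)!}\,\Delta^j\Phi_{\mathrm u}
\]
converges in $L^2_{\mathrm{loc}}$, locally uniformly in $y\in\R$. Its sum is harmonic on an open subset of $\R\times A_{\mathrm u}$, and restricts to $\Phi_{\mathrm u}$ at $y=0$. So $\Phi_{\mathrm u}$ is real analytic.
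\end{proof}

If $V_{\mathrm u}=0$, for example if $G=\Sp_{2g}$, then $f$ is constant by Corollary~\ref{CorConn}. The next section removes this assumption.

\section{End of proof}\label{SecEnd}

\begin{prop}\label{PropConst}
The function $f$ of Proposition~\ref{PropUnitary} is constant.
\end{prop}
\begin{proof}
Suppose not. View $f$ as a real analytic function on the connected manifold $\tilde X^\circ$, locally of the form $\Phi\circ b$. The jets of $\Phi$ will play the role of a transverse frame, as in Molino's theory of Riemannian foliations.

\smallskip
\noindent\fbox{Step I} \textit{Removing the symmetries of $f$.}

Each $\xi\in\mathrm{Lie}\,N_\R$ is an affine vector field on $A$. So $\xi f=(\xi\Phi)\circ b$ is a real analytic function on $\tilde X^\circ$. The subspace $\mathfrak s=\{\xi:\xi f=0\}$ is stable under $\Gamma$, hence it is an ideal. Put $V_0=\mathfrak s\cap V_\R$. Then $V_{\mathrm{nc}}\subseteq V_0\ne V_\R$.

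Let $\bar V=V_\R/V_0$ and $\bar A=A/V_0$, and regard the germs $\Phi$ as functions on $\bar A$. The image $H$ of $G(\R)^+$ in $\mathrm{GL}(\bar V)$ is compact, because $\fg_{\mathrm{nc}}$ acts trivially. Since $[\mathfrak s,V_\R]\subseteq V_0$, each element of $\mathfrak s$ acts on $\bar A$ as a constant vector field. This field kills $\Phi$, so it is zero by the definition of $V_0$. By analytic continuation, \textit{no non-zero element of $\bar V\rtimes\mathrm{Lie}\,H$ kills any germ $\Phi$.}

We claim that $H\ne1$. Otherwise $V^G\ne0$ by semisimplicity. By the theorem of the fixed part \cite[\S4]{Del}, the abelian scheme over $X$ has a constant quotient $C$ whose rational homology is the space of $G$-coinvariants of $\Q^{2g}$. The resulting morphism $X\to C$ is constant on the leaves. It is non-constant, since $b\colon\tilde X^\circ\to A$ is a submersion. This contradicts (ii).

\smallskip
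\noindent\fbox{Step II} \textit{Jets.}

Let $\mathcal P_\nu$ be the space of polynomials of degree at most $\nu$ on $\bar V$. Let $\mathrm j\Phi(a)\in\mathcal P_\nu$ be the Taylor polynomial of $\Phi$ at $a$. These polynomials define a map $\mathrm j\colon\tilde X^\circ\to\mathcal P_\nu$. It is constant on the leaves, and equivariant for $\pi_1(X)\to\Gamma\to H$.

Consider the map
\[
(a,\kappa)\mapsto\kappa\cdot\mathrm j\Phi(a),\qquad a\in\bar A,\ \kappa\in H .
\]
The kernel of its differential at $(a,1)$ consists of the $\xi\in\bar V\rtimes\mathrm{Lie}\,H$ for which the $\nu$-jet of $\xi\Phi$ vanishes at $a$. By Step~I, we can fix $\nu$ such that this kernel is zero at some point of $\tilde X^\circ$. The set $\Omega\subseteq\tilde X^\circ$ where it is zero is then open and conull. It is stable under $\pi_1(X)$, and it is a union of leaves.

Let $\Sigma=\mathrm j(\Omega)$, a $\sigma$-compact set. Over $\Omega$ the map above is an immersion, so its fibers are discrete. Hence each point of $\Sigma$ has finite stabilizer in $H$, and each $H$-orbit meets $\Sigma$ in a countable set. Apply the Lusin--Novikov theorem \cite[Theorem~18.10]{Kec} to $\Sigma\to\mathcal P_\nu/H$. It covers $\Sigma$ by Borel sets $\Sigma_1,\Sigma_2,\dots$, each meeting every $H$-orbit at most once. In each $\Gamma$-orbit, select its point in the first $\Sigma_i$ that it meets. As $\Gamma$ is countable, this gives a Borel set $\Sigma_0$ meeting each $\Gamma$-orbit in $\Sigma$ exactly once.

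\smallskip
\noindent\fbox{Step III} \textit{A Galois conjugate factor.}

Choose a simple ideal $\mathfrak h$ of $\fg_\R$ which acts non-trivially on $\bar V$. Let $\fg_1$ be the $\Q$-simple ideal of $\fg$ with $\mathfrak h\subseteq\fg_{1,\R}$. Let $\cD_1$ be the corresponding factor of $\cD$, and $\tau_1\colon\tilde X\to\cD_1$ the corresponding component of $\tau$. The image of $\Gamma$ in the adjoint group of $\fg_{1,\R}$ is discrete and Zariski dense. So this group is not compact, and $\dim\cD_1>0$.

If $\gamma\in\Gamma$ has trivial image in $H$, then it acts trivially on $\mathfrak h$. Its fixed space in $\fg_\R$ is defined over $\Q$. So it acts trivially on $\fg_1$, and hence on $\cD_1$.

Thus the stabilizer in $\Gamma$ of a point of $\Sigma$ acts on $\cD_1$ through a finite group, and has a fixed point there. Only countably many stabilizers occur, since each is the preimage of a finite subset of the image of $\Gamma$ in $H$. Choose one fixed point for each. This defines a Borel map $\Sigma_0\to\cD_1$, which extends to a $\Gamma$-equivariant Borel map $c\colon\Sigma\to\cD_1$.

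For $s,s'\in\cD_1$, let $\rho(s,s')$ be the squared Hermitian norm of $s$ in the Harish-Chandra realization of $\cD_1$ centered at $s'$. This function is bounded, invariant under the diagonal action of $G(\R)^+$, and strictly plurisubharmonic in $s$. So
\[
u(x)=\rho\big(\tau_1(x),c(\mathrm j(x))\big)
\]
descends to a bounded non-negative Borel function on a conull union of leaves of $X^\circ$. It is smooth and plurisubharmonic on each of these leaves. By Cauchy's estimates, its derivatives along the leaves are locally uniformly bounded.

We can therefore apply Stokes' formula plaque by plaque, with $d$ and $d^c$ taken along the leaves. With $T$ and $\chi_j$ as in \S\ref{SecSmoothing}, it gives $\int d(\chi_j^2u\,d^cu)\wedge T=0$. Since $u\,dd^cu\wedge T\ge0$, the Cauchy--Schwarz inequality yields
\[
\int\chi_j^2\,du\wedge d^cu\wedge T\le4\sup u^2\int d\chi_j\wedge d^c\chi_j\wedge T .
\]
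The right side tends to $0$ by Lemma~\ref{LemCut}. So $u$ is constant on almost every plaque. By strict plurisubharmonicity, so is $\tau_1$. This contradicts \eqref{EqDense}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
By \S\ref{SubRed} and Corollary~\ref{CorOneTwo}, only (ii)$\Rightarrow$(iv) remains. Lemma~\ref{LemMetric} allows us to apply Theorem~\ref{ThmSmooth}. By Proposition~\ref{PropConst}, the constants are dense in $\cI$. Hence $\cI=\R$, which is (iv).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorDecomp}]
By Proposition~\ref{PropZar}, almost every leaf is Zariski dense in its fiber of $q$. This statement is unaffected by the reductions of \S\ref{SubRed}. So almost every fiber satisfies (i), and hence (iii) for its own Betti foliation.

It remains to compare the two foliations. Off $X^\circ$ the map $b$ has rank less than $2r$, so its critical values have zero $2r$-dimensional measure. Thus for almost every $x$, the whole Betti fiber through $x$ in the universal cover of the smooth locus lies over $X^\circ$. For such $x$, the leaf of $X$ through $x$ contains the leaf of $q^{-1}(q(x))$ through $x$. We conclude by Fubini's theorem.
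\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorGeneric}]
After the reductions of \S\ref{SubRed} we have $k\ge n-g\ge1$. Apply Lemma~\ref{LemAS} at a point $x\in X^\circ$ with $\iota(x)$ Hodge generic. Then $F$ comes from an orbit of a connected normal subgroup of $\mathbb G_a^{2g}\rtimes\Sp_{2g}$. So $F$ is a point, a fiber of the universal family, or all of $\Ag$. The first two cases are impossible because $\tau$ is an immersion on the leaf. Hence $F=\Ag$ and $Y=X$, which is (i).
\end{proof}

\section{Application to torsion leaves}\label{SecTorsion}

We prove Theorem~\ref{ThmTorsion}. Arithmetic equidistribution controls the average over the conjugates, and ergodicity passes from the average to the individual conjugates.

Let $p_1,\dots,p_M$ be the ratios of the homogeneous coordinates which do not vanish identically on $X$. Shrink $X$ so that it is smooth and the $p_i$ are units. Let $\theta_i$ be the pullback by $p_i$ of the Fubini--Study form of mass $1$ on $\mathbb P^1$, and put $\theta=\sum\theta_i$. Then $\theta_{\mathrm{FS}}\le C\theta$, as one sees in the chart of the largest coordinate. For $I\subseteq\{1,\dots,M\}$ of cardinality $k$, put
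\[
p_I=(p_i)_{i\in I},\qquad\theta_I=\bigwedge_{i\in I}\theta_i,\qquad v_I=\int_X\omega^r\wedge\theta_I .
\]
For a subvariety $Z$ of dimension $k$, let $d_I(Z)$ be the degree of $p_I|_Z$, and let
\[
d(Z)=\int_Z\theta^k=k!\sum_Id_I(Z).
\]
These numbers are Galois invariant.

For $R\in\Q_{>0}^k$, let $\lambda_R$ be the Haar probability measure on $\{|z_i|=R_i\}\subseteq(\C^\times)^k$. We use the following case of the equidistribution theorem of Yuan--Zhang.

\begin{lemma}\label{LemYZ}
Each $v_I$ is finite. Assume $v_I>0$. Let $(x_j)$ be a generic sequence of torsion points in $X(\bar\Q)$ such that $R^{-1}p_I(x_j)$ is torsion in $\mathbb G_m^k$. Then the Galois orbits of the $x_j$ equidistribute to $v_I^{-1}\,\omega^r\wedge p_I^*\lambda_R$.
\end{lemma}
\begin{proof}
The N\'eron--Tate height comes from a nef adelic line bundle with curvature a positive multiple of $\omega$ \cite[Theorem~6.1.1]{YZ}. Add to it the pullback by $R^{-1}p_I$ of $\mathcal O(1,\dots,1)$ with its canonical metric. The sum is nef, and its measure at the given complex place is proportional to $\omega^r\wedge p_I^*\lambda_R$.

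By \cite[Lemma~5.4.4]{YZ} the total mass is a geometric degree. It is finite, and it does not change if $\mathcal O(1)$ is given the Fubini--Study metric instead. So $\int\omega^r\wedge p_I^*\lambda_R=v_I$. The points $x_j$ have height $0$. So $X$ has height $0$, by nefness and the fundamental inequality \cite[\S5.3]{YZ}. Now apply \cite[Theorem~5.4.3]{YZ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmTorsion}]
Let $\cC$ be the set of currents $\mathsf T$ on $X^\circ$ with $\int\mathsf T\wedge\theta^k\le1$ which have the form $\int[P_a]\,d\nu(a)$ in each foliation chart. Here the $P_a$ are the plaques and $\nu$ is a positive measure. For the weak topology, $\cC$ is compact, convex and metrizable. It contains
\[
\mathsf T_0=\omega^r\Big/\int\omega^r\wedge\theta^k ,
\]
and it contains $\mathsf T_Z=[Z\cap X^\circ]/d(Z)$ for each conjugate $Z$ of a torsion leaf. Let $\mathsf T_j$ be the average of $\mathsf T_Z$ over the conjugates of $Z_j$.

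\smallskip
\noindent\fbox{Step I} \textit{We have $\mathsf T_j\to\mathsf T_0$.}

Pass to a subsequence such that $\mathsf T_j\to\mathsf T$ and $d_I(Z_j)/d(Z_j)\to w_I$ for each $I$. Then $k!\sum w_I=1$. Fix $I$ with $w_I>0$. Let $X_I=\{\omega^r\wedge\theta_I\ne0\}$, which is the subset of $X^\circ$ where $p_I$ is \'etale on the leaves. For $j\gg0$ it contains the general point of $Z_j\cap X^\circ$. So it is conull by real analyticity, and $v_I>0$.

Take a chart $U=U_1\times U_2\subseteq X_I$ whose second coordinate is $p_I$ and whose plaques are the $\{a\}\times U_2$. Choose $R$ with $\lambda_R(U_2)>0$. Let $(\zeta_l)$ be a generic sequence of torsion points of $\mathbb G_m^k$. The Galois orbit of $R\zeta_l$ equidistributes to $\lambda_R$.

Let $E_{j,l}$ be the set of points above this orbit on the conjugates of $Z_j$. It is Galois stable. For $l$ large, each conjugate contributes $d_I(Z_j)$ points above each point of the orbit, and these are all distinct. So as $l\to\infty$, the uniform probability measure on $E_{j,l}$ converges on $U$ to
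\[
\frac{d(Z_j)}{d_I(Z_j)}\,\mathsf T_j\wedge p_I^*\lambda_R .
\]
Let $l=l(j)$ grow fast enough. Then these measures converge on $U$ to $w_I^{-1}\,\mathsf T\wedge p_I^*\lambda_R$. Since $X$ has countably many subvarieties over $K$, we can also arrange that every sequence $x_j\in E_{j,l(j)}$ is generic. By Lemma~\ref{LemYZ}, the limit is then $v_I^{-1}\omega^r\wedge p_I^*\lambda_R$. Comparing the two product measures on $U_1\times U_2$ gives
\[
\mathsf T=(w_I/v_I)\,\omega^r\quad\text{on }X_I .
\]
In particular $c=w_I/v_I$ is the same for all $I$ with $w_I>0$, and $\mathsf T\ge c\,\omega^r$ on $X^\circ$. But
\[
1\ge\int\mathsf T\wedge\theta^k\ge c\int\omega^r\wedge\theta^k\ge k!\sum_{w_I>0}c\,v_I=1 .
\]
Hence $\mathsf T=\mathsf T_0$.

\smallskip
\noindent\fbox{Step II} \textit{Individual conjugates.}

The current $\mathsf T_0$ is an extreme point of $\cC$. Indeed, suppose that $2\mathsf T_0=\mathsf T'+\mathsf T''$ in $\cC$. By the Radon--Nikodym theorem, $\mathsf T'$ and $\mathsf T''$ are multiples of $\mathsf T_0$ by bounded invariant functions. These are constant by Theorem~\ref{Main}, and the mass bound forces both constants to be $1$.

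Let $\mathbf P_j$ be the law of $\mathsf T_Z$ for a uniformly chosen conjugate $Z$ of $Z_j$. By Step~I, every limit of the $\mathbf P_j$ has barycenter $\mathsf T_0$. A probability measure whose barycenter is an extreme point is the Dirac mass at that point \cite[Proposition~1.4]{Phe}. So each neighborhood of $\mathsf T_0$ has $\mathbf P_j$-measure tending to $1$.

Finally, suppose that $\mathsf T_Z\to\mathsf T_0$ along some sequence of conjugates. The probability measures $[Z]\wedge\theta^k/d(Z)$ converge on $X^\circ$ to a probability measure, so no mass escapes from $X^\circ$. Since $\theta_{\mathrm{FS}}\le C\theta$, no mass of $[Z]\wedge\theta_{\mathrm{FS}}^k/d(Z)$ escapes either. Hence $\mu_Z\to\mu_X$, and the theorem follows.
\end{proof}

\end{document}
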